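\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\df}{def}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\vn}{\varnothing}

\begin{document}

\title[A short proof of Andr\'asfai's conjecture]
{A short proof of Andr\'asfai's conjecture in Ramsey-Tur\'an theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary: 05C35.}
\keywords{Ramsey-Tur\'an theory, triangle-free graphs, independent sets.}

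\begin{abstract}
Let $\ex(n,s)$ be the largest size of a triangle-free graph of order $n$ with
independence number at most $s$. \L uczak, Polcyn, and Reiher determined
$\ex(n,s)$ when $s/n$ exceeds $k/(3k-1)$ by at most $(600k^6)^{-1}$, using the
Brandt--Thomass\'e classification of dense triangle-free graphs and an analysis
of Vega graphs. We give a short proof which needs neither. It applies to all
$s/n\in(1/3,1/2]$ and thus establishes a conjecture of Andr\'asfai from 1962.
\end{abstract}

\maketitle

\section{Introduction}

By Mantel's theorem~\cite{M}, a triangle-free graph on $n$ vertices has at most
$n^2/4$ edges. The extremal graphs are bipartite, and much work has gone into
understanding how dense a triangle-free graph can be when it is required to be
far from bipartite.

One branch of this work concerns the minimum degree. Andr\'asfai, Erd\H{o}s, and
S\'os~\cite{AES} proved that minimum degree above $2n/5$ forces a triangle-free
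graph to be bipartite. \L uczak~\cite{L} showed that minimum degree
$(1/3+\eps)n$ forces a homomorphism to a triangle-free graph of bounded order.
Brandt and Thomass\'e~\cite{BT} then classified the maximal triangle-free graphs
with minimum degree above $n/3$ as blow-ups of the so-called Andr\'asfai graphs
and Vega graphs.

Another branch, which belongs to Ramsey-Tur\'an theory (see the
survey~\cite{SS}), restricts the independence number. Write $\ex(n,s)$ for the
maximum of $e(G)$ over all triangle-free graphs $G$ with $n$ vertices and
$\alpha(G)\le s$. Since neighbourhoods in such a graph are independent, it obeys
the \emph{trivial bound} $e(G)\le ns/2$. Constructions of Brandt~\cite{B} match
this bound asymptotically for $s\le n/3$, while Mantel's theorem covers
$s\ge n/2$. For the range in between, Andr\'asfai~\cite{A} predicted a piecewise
quadratic answer. In the formulation of \L uczak, Polcyn, and
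Reiher~\cite{LPR1}, the pieces are
\[
  g_k(n,s)=\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2\,.
\]
We prove this conjecture.

\begin{theorem}\label{thm:main}
  If $k\ge2$ and $n\ge s\ge1$ are integers with
  \begin{equation}\label{eq:range}
    \frac{k}{3k-1}\,n\le s\le\frac{k-1}{3k-4}\,n\,,
  \end{equation}
  then $\ex(n,s)=g_k(n,s)=\min_\ell g_\ell(n,s)$.
\end{theorem}

The case $k=2$ is due to Andr\'asfai~\cite{A}, and the cases $k=3,4$ to
\L uczak, Polcyn, and Reiher~\cite{LPR1,LPR3}. For general $k$, the same
authors~\cite[Theorem~1.2]{LPR2} reached the conclusion of
Theorem~\ref{thm:main} under the assumption
\[
  \frac{k}{3k-1}\le\frac sn\le\frac{k}{3k-1}+\frac1{600k^6}\,.
\]
As the two fractions in~\eqref{eq:range} differ by
$\frac1{(3k-1)(3k-4)}>\frac1{600k^6}$, Theorem~\ref{thm:main} contains their
result. Their proof invokes the Brandt--Thomass\'e theorem and then estimates
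the vertex classes in blow-ups of Andr\'asfai and Vega graphs case by case.
In~\cite{LPR4} they strengthen the Brandt--Thomass\'e theorem and announce a
proof of the whole conjecture based on this strengthening. To our knowledge,
that proof has not appeared.

The argument below involves no classification, and the only result it quotes
without proof is von Neumann's minimax theorem. It is best explained in terms of
\begin{equation}\label{eq:dtl}
  d=3s-n\,,\qquad t=s-(k-1)d\,,\qquad \lambda=kd-s\,,
\end{equation}
which satisfy
\begin{equation}\label{eq:g}
  d=t+\lambda\,,\qquad s=kt+(k-1)\lambda\,,\qquad 2g_k(n,s)=ns-t\lambda\,.
\end{equation}
Thus Theorem~\ref{thm:main} says, in particular, that the trivial bound can only
be attained when~$s/d$ is an integer. We first prove this special case by
descent and extend it to almost regular graphs. A worst counterexample to the
theorem therefore cannot be almost regular. We then show that deleting suitable
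vertices would make it worse still.

Several ingredients come from earlier work. Fact~\ref{f:hajnal} is a lemma of
Hajnal~\cite{H} (see also~\cite{LM}), with the error terms of its usual proof
retained. Lemma~\ref{l:kernel} is an approximate counterpart of a symmetrisation
lemma of \L uczak, Polcyn, and Reiher~\cite[Lemma~2.5]{LPR1}. The ideas of
studying which large independent sets are disjoint, and of testing a
counterexample by attaching new vertices to such sets, appear in~\cite{LPR3}.

The article is organised as follows. Section~\ref{sec:ind} contains two
observations on independent sets in arbitrary graphs. The known construction
for the lower bound is verified in Section~\ref{sec:lower}. Regular and almost
regular graphs are treated in Section~\ref{sec:reg}, and
Section~\ref{sec:main} completes the proof.

\section{Blow-ups and independent sets}\label{sec:ind}

A \emph{weighting} of a finite graph $G=(V,E)$ is a function
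$w\colon V\to\RR_{\ge0}$. We write
\[
  w(X)=\sum_{v\in X}w(v)\,,\qquad e(w)=\sum_{uv\in E}w(u)w(v)\,,
\]
and let $\alpha(w)$ be the largest weight of an independent set. If $w$ is
integral, the corresponding \emph{blow-up} of $G$ has a class of $w(v)$ vertices
for each $v\in V$, two vertices being adjacent when their classes come from
adjacent vertices of $G$. It has $w(V)$ vertices, $e(w)$ edges, and independence
number $\alpha(w)$, and it is triangle-free if $G$ is.

Once a number $s\ge\alpha(w)$ has been fixed, the \emph{deficiency} of an
independent set $I$ is
\[
  \df(I)=s-w(I)\ge0\,.
\]
The empty set counts as independent. If no weighting is mentioned, all weights
are~$1$.

\begin{fact}\label{f:hajnal}
  If $X_1,\dots,X_r$, where $r\ge1$, are independent sets of weight
  $s=\alpha(w)$, then there are independent sets $I_2,\dots,I_r$ such that
  \[
    w(X_1\cap\dots\cap X_r)+w(X_1\cup\dots\cup X_r)
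    =2s+\sum_{j=2}^r\df(I_j)\ge 2s\,.
  \]
\end{fact}

\begin{proof}
  The case $r=1$ is clear. For the induction step, let $C$ and $U$ be the
  intersection and the union of $X_1,\dots,X_{r-1}$. The set
  $I_r=C\cup(U\cap X_r)$ is independent, because any two of its vertices lie in
  a common set $X_j$. Since $C\subseteq U$, we have
  \begin{align*}
    w(C\cap X_r)&=w(C)+w(U\cap X_r)-w(I_r)\,,\\
    w(U\cup X_r)&=w(U)+s-w(U\cap X_r)\,,
  \end{align*}
  and the right sides add up to $w(C)+w(U)+\df(I_r)$.
\end{proof}

As a consequence, all large independent sets avoiding a given large independent
set nearly contain one and the same set of $3s-n$ vertices.

\begin{lemma}\label{l:kernel}
  Let $s\ge d\ge1$ be integers and let $G$ be a graph on $3s-d$ vertices with
  $\alpha(G)\le s$. For every independent set $I$ there is a set $B_I$ of $d$
  vertices such that every independent set $X$ disjoint from $I$ satisfies
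  \[
    |B_I\cap X|\ge d-\df(I)-\df(X)\,.
  \]
\end{lemma}

\begin{proof}
  We may assume that $r=d-\df(I)$ is positive. The graph $G-I$ has $2s-r$
  vertices. We delete $r$ of them one by one, in such a way that after $j$
  deletions the independence number is at most $s-j$. Suppose that $j<r$
  vertices have been deleted. If no independent set of size $s-j$ is left, any
  vertex can be deleted next. Otherwise, by Fact~\ref{f:hajnal}, the remaining
  independent sets of this size have at least
  \[
    2(s-j)-(2s-r-j)=r-j>0
  \]
  vertices in common, and we delete one of those.

  In the end, an independent set $X$ of $G-I$ has at most $s-r$ vertices left,
  so it has lost at least $r-\df(X)$. Hence any $d$-set containing the deleted
  vertices can serve as $B_I$.
\end{proof}

\section{Andr\'asfai graphs and the lower bound}\label{sec:lower}

The \emph{Andr\'asfai graph} $\Gamma_k$ has vertex set $\ZZ_{3k-1}$, with $i$ and
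$j$ adjacent when $i-j$ belongs to $\{k,\dots,2k-1\}$. This set of residues is
sum-free, so $\Gamma_k$ is triangle-free. The following construction is taken,
up to symmetry, from~\cite[Fact~1.5]{LPR1}, and its verification is standard
(cf.~\cite[Section~3]{LPR2}).

\begin{lemma}\label{l:lower}
  Under the assumptions of Theorem~\ref{thm:main} we have
  $\ex(n,s)\ge g_k(n,s)$.
\end{lemma}

\begin{proof}
  Condition~\eqref{eq:range} says that $t,\lambda\ge0$. Give the vertices $0$,
  $k$, $2k$ of $\Gamma_k$ the weight $t=d-\lambda$ and all others the weight
  $d$. The total weight is $(3k-1)d-3\lambda=n$. The neighbourhoods of the three
  special vertices are $\{k,\dots,2k-1\}$, $\{2k,\dots,3k-1\}$, and
  $\{1,\dots,k\}$. They cover $k$ twice and every other vertex once. So $N(v)$
  has weight $kd-\lambda=s$ for $v\ne k$, while $N(k)$ has weight $s-\lambda$.
  This gives $2e(w)=ns-t\lambda=2g_k(n,s)$.

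  It remains to check that $\alpha(w)\le s$. An independent set containing $k$
  lies in $\{1,\dots,2k-1\}$, and its extreme elements, being nonadjacent,
  differ by less than $k$. By rotational symmetry, every independent set of
  $\Gamma_k$ is covered by $k$ consecutive residues, that is, by a
  neighbourhood. Hence its weight is at most $s$.
\end{proof}

\section{Regular and almost regular graphs}\label{sec:reg}

Two vertices are \emph{twins} if they have the same neighbourhood, and a graph is
\emph{twin-free} if no two distinct vertices are twins. The next lemma takes the
place of the Brandt--Thomass\'e theorem.

\begin{lemma}\label{l:regular}
  Let $w$ be a strictly positive weighting of a twin-free, triangle-free graph
  with vertex set $V$, and let $s=\alpha(w)$. If $w(V)=3s-1$ and $w(N(v))=s$ for
  every $v\in V$, then $s$ is an integer.
\end{lemma}

\begin{proof}
  For an inclusion-maximal independent set $J$, let $C(J)$ be the set of common
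  neighbours of its vertices and put
  \[
    \vartheta(J)=w(C(J))+\df(J)\,.
  \]
  The neighbourhoods of the vertices in $J$ have the intersection $C(J)$. Their
  union is $V\sm J$, which has weight $2s-1+\df(J)$. So Fact~\ref{f:hajnal}
  provides independent sets $I_j$ with
  \begin{equation}\label{eq:descent}
    \vartheta(J)=1+\sum_j\df(I_j)\,.
  \end{equation}

  Assume that $s=\df(\vn)$ is not an integer. Among the independent sets with
  non-integral deficiency, let $I$ be one whose deficiency is minimal. Then
  \begin{equation}\label{eq:int}
    \vartheta(J)\le\df(I)\quad\text{implies}\quad\vartheta(J)\in\ZZ\,,
  \end{equation}
  because in this case all deficiencies in~\eqref{eq:descent} are smaller than
  $\df(I)$.

  Suppose first that $I$ is maximal. A common neighbour $z$ of $I$ would give
  $I=N(z)$ and $\df(I)=0$. So $C(I)=\vn$ and $\vartheta(I)=\df(I)$, contrary
  to~\eqref{eq:int}.

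  Hence $I\cup\{z\}$ is independent for some $z\notin I$. Having weight $s$, the
  independent set $N(z)$ is maximal. For the same reason every neighbourhood
  containing $N(z)$ equals $N(z)$, and the absence of twins yields
  $C(N(z))=\{z\}$. Thus $\vartheta(N(z))=w(z)\le\df(I)$, and~\eqref{eq:int} shows
  that $w(z)$ is an integer. But now $I\cup\{z\}$ contradicts the choice of $I$.
\end{proof}

We need the same conclusion for graphs that attain the trivial bound only
asymptotically. As in~\cite{LPR2}, we begin by discarding the vertices of small
degree. We then show, in the spirit of~\cite{L}, that the rest lies in a blow-up
of a graph of bounded order.

\begin{lemma}\label{l:almost}
  For $i\ge1$ let $s_i$, $d_i$ be positive integers and let $G_i$ be a
  triangle-free graph on $n_i=3s_i-d_i$ vertices with $\alpha(G_i)\le s_i$. If
  \[
    \frac{s_i}{d_i}\longrightarrow\sigma\in(1,\infty)
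    \qquad\text{and}\qquad
    \frac{n_is_i-2e(G_i)}{d_i^2}\longrightarrow0\,,
  \]
  then $\sigma$ is an integer.
\end{lemma}

\begin{proof}
  We consider only large $i$ and suppress this index. The nonnegative numbers
  $s-\deg(v)$ sum to $\eta^2d^2$, where $0\le\eta=o(1)$, so at most $\eta d$ of
  them exceed $\eta d$. Delete the corresponding vertices, and then add edges
  as long as no triangle arises. This preserves $\alpha(G)\le s$ and changes
  $d=3s-n$ by a factor $1+o(1)$. We may therefore assume that $G$ is maximal
  triangle-free and $\delta(G)\ge s-m$, where $m=o(d)$.

  Suppose that two vertices $x$, $z$ are not twins, say $u\in N(x)\sm N(z)$.
  Then $u$ and $z$ have a common neighbour $v$: this follows from maximality if
  $u\ne z$, and otherwise we take $v=x$. As $G$ is triangle-free, the sets
  $N(u)$, $N(v)$, and $N(x)\cap N(z)$ are pairwise disjoint. This gives the
  standard estimate $|N(x)\cap N(z)|\le n-2\delta(G)$, and hence
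  \begin{equation}\label{eq:far}
    |N(x)\sm N(z)|,\ |N(z)\sm N(x)|\ \ge\ 3\delta(G)-n\ \ge\ d-3m\,.
  \end{equation}

  Now fix any vertex $x$ and take $B=B_{N(x)}$ from Lemma~\ref{l:kernel}. For
  every $y\in N(x)$ the set $N(y)$ is disjoint from $N(x)$, so
  $|B\sm N(y)|\le2m$. Thus at most $2ms$ pairs $(y,z)\in N(x)\times B$ satisfy
  $y\notin N(z)$. By~\eqref{eq:far}, all but at most $2ms/(d-3m)=o(d)$ vertices
  of $B$ are twins of~$x$.

  Consequently, every class of twins has at least $(1-o(1))d$ vertices, and the
  number of classes is bounded. After passing to a subsequence, all our graphs
  are blow-ups of the same twin-free, triangle-free graph $F$, and the class
  sizes divided by $d$ converge to a weighting $w\ge1$ of $F$. In the limit,
  $w(V(F))=3\sigma-1$ and $w(N(v))=\alpha(w)=\sigma$ for every $v\in V(F)$. So
  Lemma~\ref{l:regular} applies.
\end{proof}

\section{Proof of the main result}\label{sec:main}

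We use the minimax theorem~\cite{vN} in the following form.

\begin{theorem}[von Neumann]\label{thm:minimax}
  Let $(M_{ij})$ be a finite real matrix and $\beta\in\RR$. Suppose that for
  every probability distribution $u$ on the columns some row $i$ satisfies
  $\sum_ju(j)M_{ij}\ge\beta$. Then there is a probability distribution $p$ on
  the rows such that every column $j$ satisfies $\sum_ip(i)M_{ij}\ge\beta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If~\eqref{eq:range} holds and $\ell\ne k$, then $s$ does not lie strictly between
$(\ell-1)d$ and $\ell d$, so~\eqref{eq:g} gives
$g_\ell(n,s)\ge ns/2\ge g_k(n,s)$. By Lemma~\ref{l:lower} it remains to prove
the upper bound. Fix $k\ge2$, and call $(G,s)$ a \emph{counterexample} if $G$ is
a triangle-free graph, $s\ge\alpha(G)$ is an integer, and $e(G)>g_k(n,s)$, where
$n=|V(G)|$. Here we do not require~\eqref{eq:range}. Assume that counterexamples
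exist.

\medskip
\noindent\emph{Step 1: The worst counterexamples.}
By the trivial bound and~\eqref{eq:g}, every counterexample satisfies
\[
  0<2e(G)-2g_k(n,s)\le t\lambda\le d^2/4\,.
\]
Since $kt+(k-1)\lambda=s\ge0$, both $t$ and $\lambda$ are positive. So $d>0$ and
$k-1<s/d<k$. Let $c\in(0,1/4]$ be the supremum of
$\bigl(2e(G)-2g_k(n,s)\bigr)/d^2$ over all counterexamples, and define the
quadratic form
\[
  f(x,y)=g_k(x,y)+\tfrac c2(3y-x)^2\,.
\]
Then $e(G)\le f(|V(G)|,s)$ for all triangle-free graphs $G$ and all integers
$s\ge\alpha(G)$. More generally, every weighting $w$ of a triangle-free graph
satisfies
\begin{equation}\label{eq:bound}
  e(w)\le f\bigl(w(V),y\bigr)\qquad\text{for all real }y\ge\alpha(w)\,.
\end{equation}
To see this, apply the unweighted bound to the blow-up with class sizes
$\lfloor Kw(v)\rfloor$ and to $s=\lfloor Ky\rfloor$, divide by $K^2$, and let
$K\to\infty$.

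Choose counterexamples $(G_i,s_i)$, with parameters $n_i$ and $d_i$, which
approach the supremum~$c$ and for which $s_i/d_i$ converges. From now on $s$
denotes the limit of $s_i/d_i$. In accordance with~\eqref{eq:dtl} for $d=1$, we
put
\[
  n=3s-1\,,\qquad t=s-k+1\,,\qquad\lambda=k-s\,.
\]
Then $e(G_i)/d_i^2\to f(n,s)$, and the nonnegative numbers
$(n_is_i-2e(G_i))/d_i^2$ tend to $ns-2f(n,s)=t\lambda-c$. In particular
$t\lambda\ge c>0$, whence $k-1<s<k$. So $s$ is not an integer, and
Lemma~\ref{l:almost} yields
\begin{equation}\label{eq:gap}
  t\lambda>c\,.
\end{equation}

Consider the positive numbers
\[
  a=(3k-4)\lambda+3c\qquad\text{and}\qquad b=(k-1)\lambda+c\,.
\]
The partial derivatives of $f$ at $(n,s)$ are $kt-c=s-b$ and $a$. Thus
\begin{equation}\label{eq:taylor}
  f(n+x,s+y)=f(n,s)+(s-b)x+ay+f(x,y)
\end{equation}
for all $x,y\in\RR$. At the point $(a,b)$ the three linear forms
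in~\eqref{eq:dtl} take the values $\lambda$, $c$, and $\lambda-c$, respectively.
Hence~\eqref{eq:g}, $t=1-\lambda$, and~\eqref{eq:gap} give
\begin{equation}\label{eq:second}
  2f(a,b)=ab-c(\lambda-c)+c\lambda^2=ab-c(t\lambda-c)<ab\,.
\end{equation}
We shall reach a contradiction by showing that $2f(a,b)\ge ab$.

\medskip
\noindent\emph{Step 2: Adding vertices.}
Let $\eps>0$ be small. The constants implicit in $O(\cdot)$ below depend only on
$k$, $s$, and $c$. Take $G=G_i=(V,E)$ with the constant weighting $w=1/d_i$ and
put $s'=s_i/d_i$, where $i$ is so large that
\[
  s'=s+O(\eps^2)\,,\qquad w(V)=n+O(\eps^2)\,,\qquad e(w)=f(n,s)+O(\eps^2)\,.
\]
Let $\cI$ be the family of independent sets of $G$, write $\df(X)=s'-w(X)$ for
$X\in\cI$, and set
\[
  \cL=\{I\in\cI\colon\df(I)\le\eps\}\,.
\]
This family is nonempty, since otherwise~\eqref{eq:bound} with $y=s'-\eps$
and~\eqref{eq:taylor} would give $e(w)\le f(n,s)-a\eps+O(\eps^2)$. Let $D(I,X)$
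be $1$ if $I\cap X=\vn$ and $0$ otherwise.

\begin{claim}\label{c:p}
  There is a probability distribution $p$ on $\cL$ such that every $X\in\cI$
  satisfies
  \[
    a\sum_{I\in\cL}p(I)D(I,X)+\df(X)\ge b-O(\eps)\,.
  \]
\end{claim}

\begin{proof}
  Let $u$ be any probability distribution on $\cI$, and set
  \[
    \varrho=\max_{I\in\cL}\sum_{X\in\cI}u(X)D(I,X)\in[0,1]\,.
  \]
  For each $X\in\cI$ add to $G$ a new vertex of weight $\eps u(X)$ with
  neighbourhood $X$. The resulting graph is triangle-free. An independent set
  meeting $V$ in $I$ has weight at most $s'+\eps\varrho$ if $I\in\cL$, and at
  most $w(I)+\eps<s'$ otherwise. So~\eqref{eq:bound} and~\eqref{eq:taylor} yield
  \begin{align*}
    e(w)+\eps\sum_{X\in\cI}u(X)\bigl(s'-\df(X)\bigr)
    &\le f\bigl(w(V)+\eps,\,s'+\eps\varrho\bigr)\\
    &=f(n,s)+\eps(s-b+a\varrho)+O(\eps^2)\,,
  \end{align*}
  that is,
  \[
    a\varrho+\sum_{X\in\cI}u(X)\df(X)\ge b-O(\eps)\,.
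  \]
  The claim now follows from Theorem~\ref{thm:minimax}, applied to the matrix
  with rows $I\in\cL$, columns $X\in\cI$, and entries $aD(I,X)+\df(X)$.
\end{proof}

\noindent\emph{Step 3: Removing vertices.}
For each $I\in\cL$, Lemma~\ref{l:kernel} provides a set $B_I$ with $w(B_I)=1$
such that
\[
  w(B_I\cap X)\ge D(I,X)-\eps-\df(X)\qquad\text{for all }X\in\cI\,.
\]
(When $D(I,X)=0$ this is trivial.) Define a weighting $q$ of $G$ by
\[
  q(v)=a\,w(v)\sum_{I\in\cL\colon v\in B_I}p(I)\,.
\]
Then $q\le aw$ and $q(V)=a$, and by Claim~\ref{c:p} every $X\in\cI$ satisfies
\[
  q(X)=a\sum_{I\in\cL}p(I)\,w(B_I\cap X)\ge b-(a+1)\df(X)-O(\eps)\,.
\]
Put $h=1/(a+1)$. The function $w'=w-hq$ is nonnegative, and because of
$w(X)=s'-\df(X)$ we have
\[
  w'(V)=n-ha+O(\eps)\qquad\text{and}\qquad\alpha(w')\le s-hb+O(\eps)\,.
\]
Therefore~\eqref{eq:bound} and~\eqref{eq:taylor} give
\begin{equation}\label{eq:upper}
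  e(w')\le f(n-ha,\,s-hb)+O(\eps)=f(n,s)-has+h^2f(a,b)+O(\eps)\,.
\end{equation}
On the other hand, neighbourhoods are independent, and so
\begin{align*}
  2e(w)-2e(w')&=\sum_{v\in V}hq(v)\bigl(w(N(v))+w'(N(v))\bigr)\\
  &\le ha\bigl(\alpha(w)+\alpha(w')\bigr)\le ha(2s-hb)+O(\eps)\,.
\end{align*}
This means that
\begin{equation}\label{eq:lower}
  e(w')\ge f(n,s)-has+\tfrac12h^2ab-O(\eps)\,.
\end{equation}
The numbers $a$, $b$, and $h$ do not depend on $\eps$.
Comparing~\eqref{eq:upper} with~\eqref{eq:lower} and letting $\eps\to0$, we
obtain $2f(a,b)\ge ab$, which contradicts~\eqref{eq:second}.
\end{proof}

We close with two remarks. The upper bound $e(G)\le g_k(n,s)$ was proved for all
$k\ge2$ and all $s\ge\alpha(G)$, so the second result
of \L uczak, Polcyn, and Reiher~\cite[Theorem~1.3]{LPR2} holds without its
minimum degree hypothesis. They also describe the extremal graphs near the
points $s/n=k/(3k-1)$ and conjecture that their description is valid throughout
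$(1/3,1/2]$. Our argument determines only the number of edges and leaves that
conjecture open.

\end{document}
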